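\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,dsfont,enumerate}
\usepackage[T1]{fontenc}
\usepackage[body={17cm,21.5cm},centering]{geometry}
\usepackage[colorlinks,citecolor=black,urlcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theor]{Remark}
\newtheorem{defin}[theor]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Jc}{\mathcal J}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Pc}{\mathcal P}
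\newcommand{\Qc}{\mathcal Q}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Tb}{\mathbf T}
\newcommand{\Sbf}{\mathbf S}
\newcommand{\Xb}{\mathbf X}
\newcommand{\ee}{\mathsf e}
\newcommand{\hh}{\mathfrak h}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[2]{\medskip\noindent{\bf Step~#1:} #2\\}

\title[Lenard-Balescu limit near equilibrium]{Lenard-Balescu limit for Brownian particles\\near equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For spatially homogeneous particle systems in the mean-field scaling, the Bogolyubov correction is expected to become the leading effect on times of order $N$ and to produce the Lenard-Balescu equation. We prove this at the level of fluctuations around Gibbs equilibrium, for the Langevin dynamics with friction and velocity diffusion of order $\kappa/N$. Letting first $N$ and then the size of the box tend to infinity, we derive the linearized Lenard-Balescu equation, with dynamical screening, on arbitrary intervals of the collisional timescale. The result holds in every dimension $d\ge2$, for smooth positive-definite potentials of any size, and for every $\kappa>0$; the noise may also vanish slowly and then leaves no trace in the limit. Convergence holds in $L^2$ for the full $N$-particle density. The proof rests on correlation estimates of all orders for the untruncated hierarchy. As applications, we obtain a central limit theorem for the empirical measure on the collisional timescale and the thermalization of a tagged particle.
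\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\allowdisplaybreaks

\section{Introduction}

\subsection{General overview}
Let $d\ge2$ and let $W$ be a real even Schwartz function on $\R^d$ with $\hat W\ge0$. We place $N$ particles in the periodic box $\T_L^d=(\R/L\mathbb Z)^d$, with $L\ge1$, and we set
\[\lambda^2:=\frac{L^d}N,\qquad W_L(x):=L^{-d}\sum_{k}\hat W(k)e^{ik\cdot x},\qquad K:=-\nabla W_L.\]
Here and below, sums over $k$ run over $\frac{2\pi}L\mathbb Z^d\setminus\{0\}$. The particles follow the Langevin dynamics
\begin{equation}\label{eq:traj}
\left\{\begin{array}{l}
dX_j=V_j\,dt,\\
dV_j=\lambda^2\sum_{l=1}^NK(X_j-X_l)\,dt-\kappa\lambda^2V_j\,dt+\sqrt{2\kappa}\,\lambda\,d\mathrm B^j_t,\qquad1\le j\le N,
\end{array}\right.
\end{equation}
driven by independent Brownian motions $\{\mathrm B^j\}_j$. For fixed $L$ this is the mean-field scaling, with a thermostat of strength $O(\kappa/N)$ that acts on velocities only. The temperature has been normalized to $1$, which is no restriction as the size of $W$ is arbitrary. The invariant Gibbs measure is
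\[M_N:=\mathcal Z_N^{-1}\exp\Big(-\frac{\lambda^2}2\sum_{j,l=1}^NW_L(x_j-x_l)\Big)\prod_{j=1}^NM(v_j),\qquad M(v):=(2\pi)^{-\frac d2}e^{-\frac12|v|^2}.\]
Write $\nabla_v^*=v-\nabla_v$ for the adjoint of $\nabla_v$ in $L^2(M)$. In the slow time variable, the joint density $F_N$ of the particles is given by
\begin{equation}\label{eq:Liouville}
\frac{F_N(\lambda^{-2}t)}{M_N}=e^{-tH_N}\frac{F_N(0)}{M_N},\qquad H_N:=\lambda^{-2}\Ac_N+\kappa\Sc_N,
\end{equation}
where the operators
\[\Ac_N:=\sum_jv_j\cdot\nabla_{x_j}+\lambda^2\sum_{j,l}K(x_j-x_l)\cdot\nabla_{v_j},\qquad\Sc_N:=\sum_j\nabla_{v_j}^*\cdot\nabla_{v_j}\]
are respectively skew-adjoint and nonnegative in $L^2(M_N)$.

On times of order $1$, such systems are described by the Vlasov equation and by its Bogolyubov correction, which is of order $1/N$ and is due to two-particle correlations. This correction was justified for smooth forces in~\cite{D21}, and by Duerinckx and Jabin~\cite{DJ25} for square-integrable forces with non-vanishing diffusion. See~\cite{DJ26a,DJ26b,FW26} for further progress on singular interactions on this timescale.

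For a spatially homogeneous state, the Vlasov evolution is trivial, and the Bogolyubov correction should accumulate to an effect of order $1$ on the collisional timescale $\lambda^{-2}$. This leads to the kinetic equation of Lenard~\cite{Lenard} and Balescu~\cite{Balescu}. Its linearization at $M$ is described by the quadratic form
\begin{equation}\label{eq:LB}
\Bc(\varphi,g):=\frac12\iint\overline{(\nabla\varphi(v)-\nabla\varphi(v_*))}\cdot\mathsf b(v,v_*)\,(\nabla g(v)-\nabla g(v_*))\,M(v)M(v_*)\,dvdv_*.
\end{equation}
Setting $w_k:=\frac k{|k|}\cdot v$, the collision kernel $\mathsf b$ and the dielectric function $\varepsilon_k$ are
\[\mathsf b(v,v_*):=\int_{\R^d}(k\otimes k)\,\pi\hat W(k)^2\frac{\delta(k\cdot(v-v_*))}{|\varepsilon_k(w_k)|^2}\frac{dk}{(2\pi)^d},\qquad\varepsilon_k(w):=1+\hat W(k)\int_0^\infty se^{-isw-\frac12s^2}ds.\]
Let $L^2_0(M)$ be the space of mean-zero functions in $L^2(M)$. For $\kappa\ge0$, we denote by $\Lc_\kappa$ the self-adjoint operator on $L^2_0(M)$ obtained by closing the form $\Bc(\varphi,g)+\kappa\la\nabla\varphi,\nabla g\ra$ from polynomials; see Remark~\ref{rem:form}. Thus $\Lc_0$ is the linearized Lenard-Balescu operator.

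The difficulty in deriving this equation is to control correlations on times of order $N$. For the Newtonian dynamics, consistency results were obtained on sublogarithmic times by Duerinckx~\cite{D21}, and on times $N^r$ with $r<\frac1{18}$, for a tagged particle, by Duerinckx and Saint-Raymond~\cite{DSR21}. The collisional timescale has been reached for two simplified models. Bodineau and Le Bris~\cite{BLB26} derive the linear Landau equation, without noise, for a tagged particle in an ideal gas in dimension $d\ge4$. Closest to the present work, Duerinckx and Le Bihan~\cite{DLB25} consider a tagged particle with the same two features as here: a large box and a velocity diffusion of order $\kappa/N$. They neglect screening, simplify the BBGKY hierarchy, and truncate it at a fixed order $m_0$. For $m_0\ge3$, their result requires $d\ge28m_0+70$ and $\kappa$ large depending on~$m_0$. In a different regime, Le Bihan~\cite{LB24} obtains the linearized Landau equation for a dilute gas by way of the Boltzmann equation.

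In this work, we treat the particle system~\eqref{eq:traj} itself, with screening and without truncation, for all $d\ge2$ and all $\kappa>0$.

\subsection{Main results}
We consider chaotic perturbations of equilibrium on the scale of the central limit theorem. For $g\in L^2_0(M)$, possibly complex-valued, let
\[\Pc_N[g]:=\prod_{j=1}^N\big(1+N^{-\frac12}g(v_j)\big).\]
Its norm in $L^2(M_N)$ is of order $1$. If $g$ is real and bounded, then $\Pc_N[g]M_N$ is a probability density for large~$N$. Our main result states that this structure is preserved on the collisional timescale, and that the profile $g$ solves the linearized Lenard-Balescu equation.

\begin{theor}[Lenard-Balescu limit]\label{th:main}
Let $\kappa>0$, $g_\circ\in L^2_0(M)$, and $F_N(0)=\Pc_N[g_\circ]M_N$. Set $g(t):=e^{-t\Lc_\kappa}g_\circ$. Then, for all $t_*<\infty$,
\begin{equation}\label{eq:main}
\lim_{L\uparrow\infty}\,\limsup_{N\uparrow\infty}\,\sup_{0\le t\le t_*}\Big\|\frac{F_N(\lambda^{-2}t)}{M_N}-\Pc_N[g(t)]\Big\|_{L^2(M_N)}=0.
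\end{equation}
In particular, in the same limit, the velocity density $f_N$ of one particle satisfies
\[N^\frac12\Big(\frac{f_N(\lambda^{-2}t)}M-1\Big)\to g(t)\qquad\text{in $L^2(M)$}.\]
\end{theor}

As $\kappa>0$ is arbitrary, the thermostat can be removed from the limiting equation.

\begin{cor}[Vanishing noise]\label{cor:van}
There are sequences $L_N\to\infty$ and $\kappa_N\to0$, depending only on $d,W$, with $L_N^d/N\to0$, such that for $L=L_N$ and $\kappa=\kappa_N$, for all $g_\circ$ and $t_*$ as above,
\[\lim_{N\uparrow\infty}\,\sup_{0\le t\le t_*}\Big\|\frac{F_N(\lambda^{-2}t)}{M_N}-\Pc_N[e^{-t\Lc_0}g_\circ]\Big\|_{L^2(M_N)}=0.\]
\end{cor}

Since~\eqref{eq:main} controls the whole density, it also determines the fluctuations of the empirical measure, including their correlations in time. The next result is a counterpart, for homogeneous observables, of the derivation of the fluctuating Boltzmann equation in~\cite{BGSS}.

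\begin{cor}[CLT]\label{cor:CLT}
Let $\kappa>0$, start the dynamics~\eqref{eq:traj} from $M_N$, and set, for real $\varphi\in L^2_0(M)$,
\[\zeta^N_t(\varphi):=N^{-\frac12}\sum_{j=1}^N\varphi(V_j(\lambda^{-2}t)).\]
As $N\uparrow\infty$ and then $L\uparrow\infty$, the finite-dimensional distributions of $\zeta^N$ converge to those of the centered Gaussian process $\zeta$ with covariance $\E[\zeta_s(\varphi)\zeta_t(\varphi')]=\la\varphi,e^{-|t-s|\Lc_\kappa}\varphi'\ra$.
\end{cor}

The same proof covers the tagged particle problem of~\cite{DSR21,DLB25} for the dynamics~\eqref{eq:traj}.

\begin{cor}[Tagged particle]\label{cor:tag}
Let $\kappa>0$, $g_\circ\in L^2(M)$, and $F_N(0)=g_\circ(v_1)M_N$. Let $g$ solve
\[\partial_tg+\nabla_v^*\cdot(\kappa+\mathsf D)\nabla_vg=0,\qquad g|_{t=0}=g_\circ,\qquad\mathsf D(v):=\int\mathsf b(v,v_*)M(v_*)\,dv_*.\]
Then~\eqref{eq:main} holds with $\Pc_N[g(t)]$ replaced by $g(t,v_1)$.
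\end{cor}

\begin{rem}
These results are qualitative: we have no rate for $L_N$ or $\kappa_N$. The purely Newtonian case $\kappa=0$, the nonlinear equation, and singular potentials are not covered.
\end{rem}

\subsection{Correlation estimates on the collisional timescale}
Given $p>0$ and an arbitrary initial datum $u_\circ$ with $\|u_\circ\|_{L^2(M_N)}\le1$, we study the time average
\begin{equation}\label{eq:u}
u:=\int_0^\infty e^{-pt}e^{-tH_N}u_\circ\,dt=(p+H_N)^{-1}u_\circ.
\end{equation}
To $u$ we associate a family of {\it modulated correlations} $\{\psi_m\}_{m\ge0}$, cf.\@ Definition~\ref{def:psi}. For $W=0$, they are normalized versions of the linear correlations of~\cite{BGS17,DSR21,DJ25}. They are of order~$1$ in $L^2$ and satisfy a hierarchy of the form
\[\Tb\psi_m+\kappa\lambda^2\Sbf\psi_m=\lambda(\Qc^*\psi_{m+1}-\Qc\psi_{m-1})+O(\lambda^2),\]
where $\Tb$ is the linearized Vlasov operator, $\Sbf$ is the velocity diffusion, and $\Qc$ contains one velocity derivative.

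Heuristically, a correlation lives for the Dupree time $(\kappa\lambda^2)^{-1/3}$, cf.~\cite{Dupree}, and meanwhile develops velocity oscillations at a frequency of the same size. These oscillations compensate exactly for the factor $\lambda$, so that no order of the hierarchy is negligible. However, $\Qc^*\psi_{m+1}$ only depends on the Fourier coefficients $a_k\psi_{m+1}$ of the velocity average of $\psi_{m+1}$ in one of its variables. We show that these averages do gain a factor $\lambda$, at all orders.

\begin{theor}[Correlation estimates]\label{th:corr}
For all $p,\kappa>0$, $L\ge1$, and $m\ge1$,
\[\limsup_{N\uparrow\infty}\,\sup_{u_\circ}\,\lambda^{-1}\Big(\sum_k|k|\hat W(k)\|a_k\psi_m\|^2\Big)^\frac12\,\le\,Cm^3,\]
where $C$ only depends on $d,W,p,\kappa$.
\end{theor}

The proof of Theorem~\ref{th:main} has three parts.
\begin{enumerate}[---]
\item A positive commutator estimate bounds the {\it square} of the above quantity at order $m$ by the same quantity at order $m+1$. Iterating this inequality turns the trivial bound into Theorem~\ref{th:corr} (Section~\ref{sec:frame}).
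\smallskip\item The Lenard-Balescu operator comes from correlations that have just been created. We need to exclude {\it incoming} correlations, that is, older ones that free transport is about to refocus, as in a plasma echo. The interaction can only make a particle incoming through a proportion $O(L^{1-d})$ of the wave vectors. An energy estimate for the number of incoming particles, summed over all orders, shows that their flux vanishes if $\kappa$ exceeds a fixed constant (Section~\ref{sec:in}).
\smallskip\item The resolvent~\eqref{eq:u} is bounded and analytic in the half-plane $\Rea\kappa>0$. By Vitali's theorem, convergence for large $\kappa$ thus implies convergence for every $\kappa>0$ (Section~\ref{sec:LB}).
\end{enumerate}

Several ideas are borrowed. Improving a rough bound on linear correlations by means of the hierarchy is the strategy of~\cite{DJ25}, and the use of $L^2$ bounds near equilibrium comes from~\cite{BGS17,DSR21}. The role of velocity averages and of adjoint creation and annihilation operators is stressed in~\cite{DLB25}; see~\cite{KLO} for similar graded structures in probability. Our test functions are the modulated Gibbs measures of~\cite{BJW,FW26}. Positive commutators are a classical tool in scattering theory~\cite{Kato68,Mourre}, and analyticity in the molecular diffusivity is familiar in homogenization~\cite{AM}.

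\subsection*{Notation}
\begin{enumerate}[---]
\item Constants $C,c>0$, and those implied by $\lesssim$, only depend on $d,W$, unless subscripts indicate otherwise. Those implied by $\lesssim_*$ may also depend on $L,m,p,\kappa$, but not on $N$ or $u_\circ$. We write $O(\lambda^\infty)$ for a quantity that is $\lesssim_*\lambda^n$ for every $n$.
\smallskip\item We write $X=o(1)$ if $\limsup_L\limsup_N\sup_{u_\circ}|X|=0$, all other parameters being fixed. We call $X$ {\it asymptotically bounded} if this limit is finite.
\smallskip\item We set $R:=\lambda^{-1/100}$ and always assume that $N$ is so large that $R\ge L$.
\smallskip\item We set $\ee_k(x):=L^{-d/2}e^{ik\cdot x}$, $\la\xi\ra:=(1+|\xi|^2)^{1/2}$, and
\[\nu_k:=|k|\hat W(k),\qquad\gamma_k:=\hat W(k)(1+\hat W(k))^{-\frac12},\]
so that $|k|\gamma_k\le\nu_k$ and $L^{-d}\sum_k\nu_k\lesssim1$. For a family of vectors $\{Y_k\}_k$, let $\tn{Y_k}^2:=\sum_k\nu_k\|Y_k\|^2$. Terms with $\nu_k=0$ are omitted from sums involving $\nu_k^{-1}$.
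\smallskip\item All $L^2$ spaces in velocity variables carry the weight $M$, and scalar products are antilinear on the left. We write $\|\cdot\|=\|\cdot\|_0$ for the $L^2$ norm, $\nabla_j:=\nabla_{v_j}$, and $\|\psi\|_1^2:=\|\psi\|^2+\sum_j\|\nabla_j\psi\|^2$ for the norm of the space $H^1$. A {\it polynomial} is a function that is polynomial in velocities and a trigonometric polynomial in positions.
\end{enumerate}

\section{Tools for hierarchical estimates and phase mixing}

\subsection{Self-improving hierarchies}
The following elementary observation allows us to close an infinite hierarchy from a very weak a priori bound.

\begin{lem}\label{lem:hier}
Let $x_m,c_m\ge1$ satisfy $x_m^2\le c_mx_{m+1}$ for all $m\ge1$, and assume $2^{-m}\log x_m\to0$. Then
\[x_m\le\prod_{n\ge0}c_{m+n}^{2^{-n-1}}.\]
In particular, $c_m=e^{C_0m^2}$ gives $x_m\le e^{C_1m^2}$, and $c_m=C_0m^3$ gives $x_m\le C_1m^3$, with $C_1$ only depending on~$C_0$.
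\end{lem}

\begin{proof}
By iteration, $x_m\le x_{m+r}^{2^{-r}}\prod_{n<r}c_{m+n}^{2^{-n-1}}$. Let $r\uparrow\infty$, and use $m+n\le m(1+n)$ for the two examples.
\end{proof}

\subsection{Linearized Vlasov flow}
The one-particle space is $\hh:=L^2(\T^d_L\times\R^d;M\,dxdv)$. Let $Ph=\rho_h:=\int hM\,dv$, viewed as an orthogonal projection. We define operators $A,B,T$ on $\hh$ by their action on each spatial Fourier mode: for $k\ne0$,
\[A_k:=1+\big((1+\hat W(k))^\frac12-1\big)P,\qquad B_k:=A_k^{-1},\qquad T_k:=iA_k(k\cdot v)A_k,\]
while $A_0:=1$, $B_0:=1-P$, and $T_0:=0$. Thus $A^2h=h+W_L\ast\rho_h$, the operator $B$ is a contraction, and $AB$ is the projection onto mean-zero functions. The operator $T$ is skew-adjoint and is conjugate to the linearized Vlasov operator $v\cdot\nabla_xA^2$. We set
\[\Theta_{k,t}:=e^{tT_k}1\in L^2(M).\]
Note that $\la\Theta_{k,t},f\ra=Pe^{-tT_k}f$ is the density that the state $f$ will produce after a time $t$.

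For $f\in L^2(M)$, we denote by $\tilde f(\xi)$ the unitary Fourier transform of $\sqrt Mf$. Let $\Pi_k$ be the orthogonal projection of $L^2(M)$ onto functions of $w_k$, and let $M_1$ be the standard Gaussian density on $\R$. The next lemma is a form of linear Landau damping; see e.g.~\cite[Section~3]{MV}.

\begin{lem}\label{lem:LD}
Let $k\ne0$. We have $|\varepsilon_k|\ge c$ on $\R$, and the following properties hold.
\begin{enumerate}[(i)]
\item For all $t\ge0$ and $n\ge0$,
\begin{equation}\label{eq:LD1}
|\la\Theta_{k,t},1\ra|\lesssim e^{-c|k|t},\qquad|\la\Theta_{k,t},f\ra|^2\lesssim_n\int\la\xi-tk\ra^{-n}|\tilde f(\xi)|^2d\xi+e^{-c|k|t}\|f\|^2.
\end{equation}
\item For $s\in\{0,1\}$,
\begin{equation}\label{eq:LD2}
\int_0^\infty\la tk\ra^{2s}|\la\Theta_{k,t},f\ra|^2dt\lesssim\frac{\|f\|_s^2}{|k|},\qquad\Big\|\int_0^\infty y(t)\Theta_{k,t}\,dt\Big\|_s^2\lesssim\frac1{|k|}\int_0^\infty\la tk\ra^{2s}|y(t)|^2dt.
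\end{equation}
\item The spectrum of $T_k$ is absolutely continuous and, with $\varsigma_k:=(1+\hat W(k))M_1/|\varepsilon_k|^2$,
\begin{equation}\label{eq:LD3}
\int_\R\Big(\la\Theta_{k,t},1\ra\la f,e^{tT_k}f'\ra-\la\Theta_{k,t},f'\ra\la f,\Theta_{k,t}\ra\Big)dt=\frac{2\pi}{|k|}\big\la\varsigma_k(w_k)(1-\Pi_k)f,f'\big\ra.
\end{equation}
\end{enumerate}
The bounds in~(i)--(ii) also hold for $f,y$ with values in a Hilbert space.
\end{lem}

\begin{proof}
Let $\alpha=\hat W(k)$, $w=w_k$, $f_s=\sqrt{1+\alpha}\,B_k\Theta_{k,s/|k|}$, and $\rho(s)=Pf_s=P\Theta_{k,s/|k|}$. Then $\partial_sf_s=iw(f_s+\alpha\rho)$ with $f_0=1$, hence
\[f_s=e^{isw}\Big(1+i\alpha w\int_0^se^{-irw}\rho(r)dr\Big),\qquad\rho(s)=e^{-\frac12s^2}-\alpha\int_0^s(s-r)e^{-\frac12(s-r)^2}\rho(r)dr.\]
Set $\mathsf Z(z)=\int_0^\infty e^{-isz-s^2/2}ds$. Then $\varepsilon_k=1+\alpha(1-iz\mathsf Z)$ and $\int_0^\infty e^{-isz}\rho(s)ds=\mathsf Z/\varepsilon_k$.

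We check that $\varepsilon_k$ has no zero in $\{\Ima z\le0\}$. For $\Ima z<0$, we have $z\varepsilon_k(z)=z+\alpha\int\frac{r^2M_1(r)}{r-z}dr$, which has negative imaginary part. For real $z$, we have $\Ima\varepsilon_k(z)=-\pi\alpha zM_1(z)$ and $\varepsilon_k(0)=1+\alpha$, and the case $\alpha=0$ is trivial. Moreover, $\varepsilon_k-1=O(\la z\ra^{-2})$ and $\mathsf Z=O(\la z\ra^{-1})$ for $\Ima z\le1$. As $\alpha$ stays in a compact interval, we deduce $|\varepsilon_k|\ge c$ on $\{\Ima z\le c\}$. Shifting the contour in the inversion formula for $\mathsf Z/\varepsilon_k-\mathsf Z$ then gives $|\rho(s)|\lesssim e^{-cs}$. Since $1+i\alpha z\mathsf Z/\varepsilon_k=(1+\alpha)/\varepsilon_k$, it follows that
\begin{equation}\label{eq:asym}
\|\Theta_{k,t}-e^{itk\cdot v}\mathsf m_k\|_1\lesssim e^{-c|k|t},\qquad\mathsf m_k:=\sqrt{1+\alpha}\,/\varepsilon_k(w).
\end{equation}
The function $\mathsf m_k$ and all its derivatives are bounded uniformly in $k$, so $\tilde{\mathsf m}_k$ is uniformly Schwartz. This yields~\eqref{eq:LD1}, and the first bound in~\eqref{eq:LD2} follows by integration. The second one follows from~\eqref{eq:asym} and Plancherel's identity in the variable $w$.

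We turn to~(iii). Write $T_k=i|k|J$ with $J=A_kwA_k$. On $\ker\Pi_k$, the operator $J$ is the multiplication by $w$. On the range of $\Pi_k$, the vector $1$ is cyclic, because the vectors $J^n1$ span the polynomials in $w$. Its spectral measure has density $\varsigma_k$, as we see by letting $t\uparrow\infty$ in $\la1,\Theta_{k,r}\ra=\la\Theta_{k,t},\Theta_{k,t+r}\ra$ and using~\eqref{eq:asym}. By the spectral theorem and Plancherel's identity, the integrals of the two terms in~\eqref{eq:LD3} are thus $\frac{2\pi}{|k|}\la f,\varsigma_k(J)f'\ra$ and $\frac{2\pi}{|k|}\la f,\varsigma_k(J)\Pi_kf'\ra$.
\end{proof}

\begin{rem}\label{rem:form}
Integrating out the Dirac mass in~\eqref{eq:LB} gives
\begin{equation}\label{eq:Bk}
\Bc=\int_{\R^d}\Bc_k\,\frac{dk}{(2\pi)^d},\qquad\Bc_k(\varphi,g):=\frac{\pi\gamma_k^2}{|k|}\big\la\varsigma_k(w_k)(1-\Pi_k)\,k\cdot\nabla\varphi,\,k\cdot\nabla g\big\ra.
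\end{equation}
Hence $\Bc$ is nonnegative and bounded on $H^1$, and for $\kappa>0$ the form domain of $\Lc_\kappa$ is $H^1\cap L^2_0(M)$. If $\varphi$ is a polynomial, then $\Bc(\varphi,g)=\la J_\varphi,\nabla g\ra=\la\nabla^*\cdot J_\varphi,g\ra$ for a vector field $J_\varphi\in H^1$. So $\Bc$ comes from a symmetric operator and is closable. By monotone convergence of forms~\cite[Theorem~VIII.3.11]{Kato}, $e^{-t\Lc_\kappa}\to e^{-t\Lc_0}$ strongly as $\kappa\downarrow0$, locally uniformly in $t$.
\end{rem}

\subsection{Incoming states}
On the spatial mode $q$, free transport moves the velocity frequency from $\xi$ to $\xi-tq$. A state will therefore produce a density in the future if $\xi$ is close to the half-line $\R^+q$. To select such states, we fix smooth functions $\theta,\beta:\R\to[0,1]$ such that $\theta=0$ on $(-\infty,1]$, $\theta'>0$ on $(1,5)$, $\theta=1$ on $[5,\infty)$, while $\beta=1$ on $(-\infty,1]$ and $\beta=0$ on $[2,\infty)$. For $q\ne0$, write $\xi=sq+\xi^\perp$ with $\xi^\perp\perp q$, and set
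\[\chi(q,\xi):=\theta(s/R^2)\,\beta(|\xi^\perp|/R),\qquad\dot\chi(q,\xi):=q\cdot\nabla_\xi\big(\chi(q,\xi)^2\big)\ge0.\]
Both symbols are set to $0$ for $q=0$. We use the same letters for the self-adjoint operators on $\hh$ that act on the mode $q$ by multiplying $\tilde f$ by these symbols.

On the support of $\chi$ we have $|\xi|\ge R^2/L$, and $|\nabla_\xi\chi|\lesssim R^{-1}$ everywhere. In terms of $\tilde f$, the operators $v$ and $\nabla_v$ become $i\nabla_\xi$ and $i\xi+\frac i2\nabla_\xi$. Hence,
\begin{equation}\label{eq:chi0}
\|\chi f\|\lesssim_*R^{-2}\|f\|_1,\qquad\|[\nabla_v,\chi]\|\lesssim R^{-1},\qquad\|\chi P\|+\|\chi vP\|=O(\lambda^\infty).
\end{equation}
Item~(i) below is where we take advantage of the size of the box.

\begin{lem}\label{lem:chi}
The following properties hold, also for $f$ with values in a Hilbert space.
\begin{enumerate}[(i)]
\item \emph{Few wave vectors produce incoming states:}
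\begin{equation}\label{eq:line}
\tn{\chi\ee_{\pm k}f}^2\lesssim L^{1-d}\|f\|^2.
\end{equation}
\item \emph{Monotonicity:} for $0\le t\le3R^2$ and $k\ne0$,
\begin{align}
\|\chi e^{-tT}f\|&\le\|\chi f\|+O(\lambda^\infty)\|f\|,\label{eq:mono1}\\
\|\chi\ee_ke^{-tT}f\|&\le\|\chi\ee_kf\|+C_L\la t\ra^2|k|R^{-1}\|f\|.\label{eq:mono2}
\end{align}
\item \emph{Flux:} for $f\in H^1$ with Fourier modes $f_k$, the first pairing being computed mode by mode,
\begin{gather}
2\Rea\la\chi^2f,Tf\ra=\la f,\dot\chi f\ra+O(\lambda^\infty)\|f\|^2,\label{eq:flux1}\\
R^{-2}\int_{2R^2}^{3R^2}\sum_k|k|\,|\la\Theta_{k,t},f_k\ra|^2dt\lesssim\la f,\dot\chi f\ra+\lambda^3\|f\|^2.\label{eq:flux2}
\end{gather}
\end{enumerate}
\end{lem}

\begin{proof}
We have $\|\chi\ee_kf\|^2=L^{-d}\sum_q\int\chi(q+k,\xi)^2|\tilde f_q(\xi)|^2d\xi$. If $\chi(q+k,\xi)\ne0$, then $q+k$ lies within distance $2/R\le2/L$ of the line $\R\xi$. For fixed $q,\xi$, this leaves $O(L)$ lattice points $k$ in each unit ball, and~\eqref{eq:line} follows from the decay of $\nu_k$.

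Next, write $T=T^0+T'$ with $T^0=v\cdot\nabla_x$. As $PvP=0$, we have
\[T'_q=i\big((1+\hat W(q))^\frac12-1\big)(q\cdot vP+Pq\cdot v),\]
so that $T'$ is bounded and $\|\chi\ee_kT'\|=O(\lambda^\infty)$ for all $k$, including $k=0$. By monotonicity of $\theta$,
\[\chi(q+k,\xi-tq)\le\chi(q+k,\xi-t(q+k))+Ct|k|R^{-1}\le\chi(q+k,\xi)+Ct|k|R^{-1}.\]
This proves~(ii) with $T^0$ in place of $T$. The formula $e^{-tT}=e^{-tT^0}-\int_0^te^{-rT^0}T'e^{-(t-r)T}dr$ then gives~(ii).

Since $T^0$ acts as $-q\cdot\nabla_\xi$, an integration by parts yields~\eqref{eq:flux1}. Finally, we have $\dot\chi(k,\xi)\gtrsim R^{-2}$ when $|\xi^\perp|\le R$ and $\frac32R^2\le s\le4R^2$. Outside this region, $|\xi-tk|\ge R$ for all $t\in[2R^2,3R^2]$. Integrating~\eqref{eq:LD1} with $n=400$ gives~\eqref{eq:flux2}.
\end{proof}

\section{Framework for correlation estimates}\label{sec:frame}

\subsection{Modulated correlations}
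Let $\Hc_m$ be the symmetric subspace of $\hh^{\otimes m}$. Let $\Hc_m^0\subset\Hc_m$ be the $m$-th symmetric power of $\ee_0L^2_0(M)$; we identify the latter space with $L^2_0(M)$. We use the standard Fock space notation. For a one-particle operator $O$, we write $O^{(j)}$ for its action on the $j$-th variable and $\dG(O)=\sum_jO^{(j)}$. The annihilation operator $a(f):\Hc_m\to\Hc_{m-1}$ is $\sqrt m$ times the scalar product with $f$ in the last variable, and $a^*(f)$ is its adjoint. Thus,
\[[a(f),a^*(g)]=\la f,g\ra,\qquad[a(f),\dG(O)]=a(O^*f).\]
On the vector $\Exp(h):=\{h^{\otimes m}/\sqrt{m!}\}_{m\ge0}$, the operator $a(f)$ is the multiplication by $\la f,h\ra$, the operator $a^*(g)$ is the derivative with respect to $h$ in the direction $g$, and $\dG(O)$ acts as $a^*(Oh)$. We set
\[\Tb:=\dG(T),\qquad\Sbf:=\dG(\nabla_v^*\cdot\nabla_v),\qquad a_{k,t}:=a(\ee_k\Theta_{k,t}),\qquad a_k:=a_{k,0}.\]

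Let $\eta:=\lambda\sum_j\delta_{x_j}-\lambda^{-1}$ be the fluctuation of the spatial density, so that the Gibbs weight in $M_N$ equals $\exp(-\frac12\int\eta\,W_L\ast\eta)$. For mean-zero $h\in\hh$, define
\begin{equation}\label{eq:Eh}
E_h:=\exp\Big(\int\eta\,W_L\ast\rho_h-\frac12\int\rho_h\,W_L\ast\rho_h\Big)\prod_{j=1}^N\big(1+\lambda h(x_j,v_j)\big).
\end{equation}
Up to normalization, $E_hM_N$ is the modulated Gibbs measure with profile $(1+\lambda h)M$. Expanding in powers of $h$, we define linear maps $I_m$, from symmetric tensors of order $m$ to functions of the $N$ particles, by
\[E_{Bh}=\sum_{m\ge0}\frac1{\sqrt{m!}}I_m(h^{\otimes m})=:I\Exp(h),\qquad h\in\hh.\]

\begin{lem}\label{lem:Gram}
The maps $I_m:\Hc_m\to L^2(M_N)$ satisfy
\[\|I_m\|\le e^{C_Lm^2},\qquad\lim_{N\uparrow\infty}\|I_m\|=1,\qquad\Sc_NI_m=I_m\Sbf.\]
In addition, $I_m$ is a contraction on $\Hc_m^0$, and $I\Exp(\ee_0g)=\Pc_N[g]$ for $g\in L^2_0(M)$.
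\end{lem}

\begin{proof}
Let $\mathsf g$ be a centered Gaussian field on $\T^d_L$ with covariance $W_L$. It is smooth, has zero spatial average, and satisfies $\E[e^{i\int\mathsf g\mu}]=e^{-\frac12\int\mu W_L\ast\mu}$. Given mean-zero $h,h'$, we complete the square in the exponent of $E_hE_{h'}M_N$ and apply this identity with $\mu=\eta-\rho_h-\rho_{h'}$. The particles then decouple and we get
\[\int E_hE_{h'}M_N=e^{\int\rho_hW_L\ast\rho_{h'}}\,\frac{\E\big[e^{-i\int\mathsf g(\rho_h+\rho_{h'})}(z+N^{-1}X)^N\big]}{\E[z^N]},\]
where
\[z:=L^{-d}\int e^{i\lambda\mathsf g},\qquad X:=\int(\rho_h+\rho_{h'})\frac{e^{i\lambda\mathsf g}-1}\lambda+\iint hh'e^{i\lambda\mathsf g}M.\]
The denominator is the average of the Gibbs weight over uniform positions, so it is at least $e^{-L^dW_L(0)/2}$ by Jensen's inequality. Also, $(z+N^{-1}X)^N=\sum_nc_nX^n/n!$ with $|c_n|\le1$ and $c_n\to e^{-\frac12\int\mathsf g^2}$ as $N\uparrow\infty$.

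The part of bidegree $(m,m)$ of the above identity gives the kernel of $I_m^*I_m/m!$. It is a sum of products of linear forms in $h$ or $h'$, of norm at most $\|\mathsf g\|_{L^2}$, and of bilinear forms in $(h,h')$, of norm at most $C$. Each such product is the kernel of a tensor product of operators, whose norm is the product of the norms. Hence $\|I_m\|^2\le C_LC^mm!\,\E[(1+\|\mathsf g\|_{L^2})^{2m}]$, which gives the first bound.

As $N\uparrow\infty$, all these forms converge in norm for almost every $\mathsf g$. By dominated convergence, $I_m^*I_m$ converges in norm, and the limiting generating function is $\exp(\iint hh'M+\int\rho_hW_L\ast\rho_{h'})=\exp\la A\bar h,Ah'\ra$. Replacing $h,h'$ by $Bh,Bh'$, this means $I_m^*I_m\to(AB)^{\otimes m}$, which has norm $1$.

Since $P\nabla_v^*=0$, the function $\Sc_NE_h$ is the derivative of $E_h$ in the direction $\nabla_v^*\cdot\nabla_vh$. As $B$ commutes with $\nabla_v^*\cdot\nabla_v$, this gives $\Sc_NI_m=I_m\Sbf$. The last claims follow from $E_{\ee_0g}=\Pc_N[g]$ and $\la\Pc_N[g],\Pc_N[g']\ra=(1+N^{-1}\la g,g'\ra)^N$.
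\end{proof}

\begin{defin}\label{def:psi}
For $u,u_\circ$ as in~\eqref{eq:u}, the modulated correlations are $\psi_m:=I_m^*u$ and $\psi^\circ_m:=I_m^*u_\circ$, for~$m\ge0$.
\end{defin}

The energy estimate for~\eqref{eq:u} reads $p\|u\|^2+\kappa\sum_j\|\nabla_ju\|^2\le\|u\|$. As $I_m$ intertwines $\Sbf$ and $\Sc_N$, we have $\|\psi_m\|_1\le\|I_m\|\|u\|_1$, hence
\begin{equation}\label{eq:apriori}
\|\psi_m\|_1\lesssim_{p,\kappa}e^{C_Lm^2},\qquad\limsup_{N\uparrow\infty}\,\sup_{u_\circ}\|\psi_m\|_1\lesssim_{p,\kappa}1.
\end{equation}

\subsection{Hierarchy of equations}
The interaction is described by the operator $\Qc:\Hc_m\to\Hc_{m+1}$ given by
\[\Qc:=\sum_ka_k^*\Gc_k,\qquad\Gc_k:=\dG(G_k),\qquad G_kh:=i\gamma_kB(\ee_{-k}\,k\cdot\nabla_vh).\]
For $\Phi\in\Hc_m$ and $\Psi\in\Hc_{m+1}$, the Cauchy-Schwarz inequality yields
\begin{equation}\label{eq:Q}
\sum_k\nu_k^{-1}\|\Gc_k\Phi\|^2\lesssim m\sum_j\|\nabla_j\Phi\|^2,\qquad|\la\Qc\Phi,\Psi\ra|\lesssim m^\frac12\|\Phi\|_1\tn{a_k\Psi}.
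\end{equation}
The advantage of the choice~\eqref{eq:Eh} is that the two leading interaction terms in the hierarchy are exactly adjoint.

\begin{lem}[Hierarchy for modulated correlations]\label{lem:BBGKY}
For all $m\ge1$, in the sense of distributions,
\begin{equation}\label{eq:hier}
\Tb\psi_m+\kappa\lambda^2\Sbf\psi_m=\lambda(\Qc^*\psi_{m+1}-\Qc\psi_{m-1})+\lambda^2\mathsf r_m,\qquad\mathsf r_m:=\psi_m^\circ-p\psi_m+(\Rc^*\psi)_m,
\end{equation}
where the operator $\Rc:\Hc_m\to\bigoplus_{n\le m}\Hc_n$ depends polynomially on $\lambda$ and has the following properties.
\begin{enumerate}[(i)]
\item We have $\|(\Rc^*\psi)_m\|\le e^{C_Lm^2}\sum_{n\le m}\|\psi_n\|_1$, hence $\|\mathsf r_m\|\lesssim_{p,\kappa}e^{C_Lm^2}$.
\item If $\Phi\in\Hc^0_m$ is a polynomial, then $\Rc\Phi$ is orthogonal to all functions that do not depend on positions.
\end{enumerate}
\end{lem}

\begin{proof}
We show that, on polynomials,
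\begin{equation}\label{eq:intertw}
\Ac_NI=I\big(\Tb+\lambda(\Qc-\Qc^*)+\lambda^2\Rc\big).
\end{equation}
Testing the equation $(p+H_N)u=u_\circ$ with $I_m\Phi$ then gives~\eqref{eq:hier}. Let $h$ be a mean-zero polynomial. All formulas below are identities between formal power series in $h$, and $\partial$ denotes the derivative with respect to~$h$.

\step1{Derivatives of $E_h$.}
Let $\eta_h:=\eta-\rho_h$, and define for a function $g$ on phase space
\[\ell_h(g):=\sum_j\frac{\lambda g}{1+\lambda h}(x_j,v_j)-\lambda^{-1}\iint gM.\]
If $b=b(x)$, then $\ell_h((1+\lambda h)b)=\int b\,\eta_h$, and this vanishes for constant $b$. Differentiating~\eqref{eq:Eh}, we find for mean-zero $g$,
\begin{equation}\label{eq:dE}
E_h^{-1}\partial E_h[g]=\ell_h(g)+\int\eta_h\,W_L\ast\rho_g=\ell_h\big(g+(1+\lambda h)W_L\ast\rho_g\big).
\end{equation}
We invert this relation. The operator $\Sigma:=1-B^2$ is the velocity average followed by the convolution with a bounded function, and $\Sigma g-W_L\ast\rho_{B^2g}$ is a constant. Any $g$ can be written as $g=B^2g'+(1+\lambda h)\Sigma g'$ with $g'=(1+\lambda h\Sigma)^{-1}g$. Therefore,
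\begin{equation}\label{eq:inv}
\ell_h(g)E_h=\partial E_h[C_hg],\qquad C_h:=B^2(1+\lambda h\Sigma)^{-1}.
\end{equation}

\step2{Action of the Liouville operator.}
Consider the nonlinear Vlasov operator
\[\Vc(h):=v\cdot\nabla_x(h+W_L\ast\rho_h)-\lambda(K\ast\rho_h)\cdot\nabla_v^*h.\]
Setting $j_h:=\int vhM\,dv=\int\nabla_vh\,M\,dv$, we have $\rho_{\Vc(h)}=\operatorname{div}j_h$. The force on particle $j$ is $\lambda(K\ast\eta)(x_j)$, so that
\begin{align*}
E_h^{-1}\Ac_NE_h&=\sum_j\lambda\Big(\frac{v\cdot\nabla_xh+\lambda(K\ast\eta)\cdot\nabla_vh}{1+\lambda h}+v\cdot\nabla W_L\ast\rho_h\Big)(x_j,v_j)\\
&=\ell_h\big(\Vc(h)+\lambda(K\ast\eta_h)\cdot\nabla_vh\big)+\int(K\ast\eta_h)\cdot j_h.
\end{align*}
The last integral equals $\int\eta_h\,W_L\ast\rho_{\Vc(h)}$. We expand $K\ast\eta_h=\sum_k\hat K(k)\ee_k\int\ee_{-k}\eta_h$, where $\hat K(k)=-ik\hat W(k)$, and we set
\[g_k:=C_h\big(\ee_k\hat K(k)\cdot\nabla_vh\big),\qquad g_k':=C_h\big((1+\lambda h)\ee_{-k}\big).\]
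By~\eqref{eq:dE} and~\eqref{eq:inv}, we obtain
\[\Ac_NE_h=\partial E_h[\Vc(h)]+\lambda\sum_k\Big(\int\ee_{-k}\eta_h\Big)\partial E_h[g_k],\qquad\Big(\int\ee_{-k}\eta_h\Big)E_h=\partial E_h[g_k'].\]
Differentiating the second identity in the direction $g_k$ and inserting the result into the first one,
\begin{equation}\label{eq:AE}
\Ac_NE_h=\partial E_h[\Vc(h)]+\lambda\sum_k\Big(\partial^2E_h[g_k,g_k']+\partial E_h\big[\partial g_k'[g_k]\big]+\Big(\int\ee_{-k}\rho_{g_k}\Big)E_h\Big).
\end{equation}

\step3{Conclusion.}
We replace $h$ by $Bh$ in~\eqref{eq:AE}. A derivative in a mean-zero direction $g$ then corresponds to applying $a^*(Ag)$ to $\Exp(h)$. Using $A\nabla_v^*=\nabla_v^*$, we compute
\[A\Vc(Bh)=Th-\lambda\sum_k\la\ee_k,h\ra G_k^*h,\]
so the first term of~\eqref{eq:AE} gives $\Tb-\lambda\Qc^*$. Using $\nabla_vB=\nabla_v$, we have, to leading order in $\lambda$,
\[Ag_k=B(\ee_k\hat K(k)\cdot\nabla_vh),\qquad Ag_k'=(1+\hat W(k))^{-\frac12}\ee_{-k},\]
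so the leading part of the second derivatives gives $\lambda\sum_ka_{-k}^*\Gc_{-k}=\lambda\Qc$. Next, $\partial g_k'$ contains a factor $\lambda$. The leading part of $\int\ee_{-k}\rho_{g_k}$ is $L^{-d}(1+\hat W(k))^{-1}\hat K(k)\cdot\int j_h$, which is odd in $k$ and sums to zero. All remaining terms thus carry a factor $\lambda^2$. They define $\lambda^2\Rc$, and~\eqref{eq:intertw} follows. Each of them has at least as many factors $h$ as derivatives of $E_h$, so $\Rc$ does not increase the order.

On $\Hc_m$, only terms with at most $m$ factors $h$ contribute. Each is an absolutely convergent sum over $k$ of expressions that are built from one factor $\nabla_vh$ by $O(m)$ of the following operations: multiplication by $\ee_{\pm k}$, application of $A$, $B$, or $\Sigma$, integration, and the map $g\otimes h\mapsto h\Sigma g$. The last map is bounded from $\hh\otimes\hh$ to $\hh$ since $\Sigma$ has a bounded kernel. Hence $\|\Rc\Phi\|\le e^{C_Lm^2}\|\Phi\|_1$. All these operations commute with $\Sbf$, while $\nabla_v$ lowers its eigenvalue by exactly one. The same bound therefore holds for $\Rc^*$, which proves~(i).

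Finally, let $h$ be independent of $x$. Then $C_h$ preserves each spatial mode $k$, and acts in the same way on the modes $k$ and $-k$. The last two terms in the sum in~\eqref{eq:AE} are then odd in $k$ and cancel. The second derivatives create two particles in the nonzero modes $\pm k$. This proves~(ii).
\end{proof}

In the sequel, we test~\eqref{eq:hier} with functions in $H^1$. This is legitimate: all terms other than $\Tb\psi_m$ belong to the dual of $H^1$, and $\Tb$ is bounded from $H^1$ to $L^2$ on each spatial mode, so pairings can be computed mode by mode.

\subsection{Estimates on velocity averages}
We prove the following stronger form of Theorem~\ref{th:corr}.

\begin{prop}\label{prop:avg}
For all $p,\kappa>0$, the quantities $\varrho_m:=\lambda^{-1}(\sum_k\nu_k\sup_{t\ge0}\|a_{k,t}\psi_m\|^2)^{1/2}$ satisfy
\[\varrho_m\lesssim_*1,\qquad\limsup_{N\uparrow\infty}\,\sup_{u_\circ}\varrho_m\lesssim_{p,\kappa}m^3.\]
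\end{prop}

\begin{proof}
Given times $t_k\ge0$, let $\omega$ be the nonnegative operator on $\hh$ that vanishes on the zero mode and acts on the mode $k$ by
\[\omega_kf:=\nu_k\int_{t_k}^\infty\la\Theta_{k,t},f\ra\,\Theta_{k,t}\,dt.\]
By~\eqref{eq:LD2}, it is bounded on $L^2$ and on $H^1$, uniformly in $L$ and $\{t_k\}_k$. We test~\eqref{eq:hier} with $\Psi:=\dG(\omega)\psi_m$, which satisfies $\|\Psi\|_1\lesssim m\|\psi_m\|_1$. Since $\la\Theta_{k,t},T_kf\ra=-\partial_t\la\Theta_{k,t},f\ra$, the transport term gives
\[2\Rea\la\Psi,\Tb\psi_m\ra=\sum_k\nu_k\|a_{k,t_k}\psi_m\|^2.\]
Next, we have
\[a_k\Psi=\dG(\omega)a_k\psi_m+\nu_k\int_{t_k}^\infty\la1,\Theta_{k,t}\ra\,a_{k,t}\psi_m\,dt,\]
so that $\tn{a_k\Psi}\lesssim m\lambda\varrho_m$ by~\eqref{eq:LD1}. Setting $D_m:=1+\|\psi_{m-1}\|_1+\|\psi_m\|_1$, the bound~\eqref{eq:Q} then yields
\[|\la\Qc\Psi,\psi_{m+1}\ra|+|\la\Psi,\Qc\psi_{m-1}\ra|\lesssim\lambda m^\frac32D_m(\varrho_{m+1}+\varrho_m).\]
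Also, $|\la\Psi,\Sbf\psi_m\ra|\lesssim mD_m^2$. Note that $\varrho_m\lesssim\lambda^{-1}m^{1/2}\|\psi_m\|$ is finite. Dividing by $\lambda^2$, taking the supremum over~$\{t_k\}_k$, and using Young's inequality, we get
\begin{equation}\label{eq:rec}
(1+\varrho_m)^2\lesssim_\kappa m^3D_m^2(1+\varrho_{m+1})+\|\mathsf r_m\|\sup_{\{t_k\}}\|\Psi\|.
\end{equation}

We use this inequality twice. First, by~\eqref{eq:apriori} and Lemma~\ref{lem:BBGKY}(i), it gives $(1+\varrho_m)^2\le e^{C_0m^2}(1+\varrho_{m+1})$, where $C_0$ does not depend on $m,N,u_\circ$. For fixed $N$, the trivial bound on $\varrho_m$ allows us to apply Lemma~\ref{lem:hier}, and we obtain $\varrho_m\le e^{C_1m^2}$ with $C_1$ also independent of $m,N,u_\circ$.

We deduce that the last term in~\eqref{eq:rec} tends to $0$ as $N\uparrow\infty$. Indeed, for any $t_0\ge1$, using~\eqref{eq:LD2} with $s=1$ for $t\ge t_0$,
\[\|\Psi\|^2\lesssim m\la\psi_m,\dG(\omega)\psi_m\ra\le m\sum_k\nu_k\int_0^\infty\|a_{k,t}\psi_m\|^2dt\lesssim_*t_0\lambda^2+t_0^{-2}.\]
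By~\eqref{eq:apriori} and~\eqref{eq:rec}, the numbers $x_m:=1+\limsup_N\sup_{u_\circ}\varrho_m\le1+e^{C_1m^2}$ thus satisfy $x_m^2\lesssim_{p,\kappa}m^3x_{m+1}$, now with a constant independent of $L$. A second application of Lemma~\ref{lem:hier} gives the result.
\end{proof}

\section{Incoming correlations}\label{sec:in}
We first remove very high frequencies. Denoting by $k_j$ the spatial frequency of the $j$-th particle, set
\[\phi_m:=\Xb\psi_m,\qquad\Xb:=\beta(\lambda^\frac32\Sbf)\exp\Big(-R^{-3}\sum_j|k_j|\Big).\]
A velocity derivative costs at most $C\lambda^{-3/4}$ on the range of $\Xb$. As $a_k\Xb=e^{-|k|/R^3}\Xb a_k$, we also have
\begin{equation}\label{eq:phi}
\|\phi_m\|_1\le\|\psi_m\|_1,\qquad\tn{a_k\phi_m}\le\lambda\varrho_m.
\end{equation}
Write $\chi_j:=\chi^{(j)}$. The number of incoming particles is $\Omega:=\sum_j\chi_j^2$, and the associated flux and dissipation are
\[\Fc_m:=\lambda^{-2}\la\phi_m,\dG(\dot\chi)\phi_m\ra,\qquad\Dc_m:=\sum_{j,l=1}^m\|\chi_j\nabla_l\phi_m\|^2.\]
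The goal of this section is the following result, which plays the role of molecular chaos.

\begin{prop}\label{prop:in}
There is $\kappa_0>0$, only depending on $d,W$, such that $\Fc_m=o(1)$ for all $\kappa\ge\kappa_0$, $p>0$, and~$m\ge1$.
\end{prop}

\subsection{Effect of the frequency cutoff}
The cutoff leaves the hierarchy unchanged up to negligible errors.

\begin{lem}\label{lem:cut}
For all $m\ge1$,
\begin{equation}\label{eq:hier-phi}
\Tb\phi_m+\kappa\lambda^2\Sbf\phi_m=\lambda(\Qc^*\phi_{m+1}-\Qc\phi_{m-1})+\Ec_m,\qquad|\la\Omega\phi_m,\Ec_m\ra|\lesssim_*\lambda^2R^{-2},
\end{equation}
and in addition
\begin{equation}\label{eq:Tphi}
\|\Tb\phi_m+\lambda\Qc\phi_{m-1}\|\lesssim_*\lambda R^{-3},\qquad\|\Tb\phi_m\|\lesssim_*\lambda.
\end{equation}
\end{lem}

\begin{proof}
Applying $\Xb$ to~\eqref{eq:hier}, we find
\[\Ec_m=\lambda^2\Xb\mathsf r_m+[\Tb,\Xb]\psi_m-\lambda[\Xb,\Qc]^*\psi_{m+1}-\lambda[\Xb,\Qc]\psi_{m-1}.\]
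We estimate the norm of each term and its pairing with $\Omega\phi_m$. By~\eqref{eq:chi0}, \eqref{eq:phi}, and Proposition~\ref{prop:avg},
\[\|\Omega\phi_m\|\lesssim_*R^{-2},\qquad\|\Omega\phi_m\|_1\lesssim_*1,\qquad\tn{a_k\Omega\phi_m}\lesssim_*\lambda.\]
The first term thus has norm $\lesssim_*\lambda^2$ and pairing $\lesssim_*\lambda^2R^{-2}$.

As $v=\nabla_v+\nabla_v^*$, the operator $\Tb$ is a sum of two terms that shift the eigenvalue of $\Sbf$ by $\pm1$, each bounded by $C\sum_j|k_j|(1+\Sbf)^{1/2}$. Hence $[\Tb,\Xb]$ has norm $\lesssim R^3\lambda^{3/4}$. It acts within the spectral subspace $\{\Sbf\ge\lambda^{-3/2}-1\}$, on which $\|\cdot\|\le\lambda^{3/4}\|\cdot\|_1$. The second term thus has norm $\lesssim_*R^3\lambda^{3/2}$ and pairing $\lesssim_*R^3\lambda^{9/4}$.

Finally, $[\Xb,\Qc]=\sum_ka_k^*\Gc_k'$ with $\Gc_k':=e^{-|k|/R^3}\Xb\Gc_k-\Gc_k\Xb$. Each $G_k^{(j)}$ lowers $\Sbf$ by one and changes $\sum_l|k_l|$ by at most $|k|$, hence
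\[\|\Gc_k'\Phi\|\lesssim_*\nu_k\la k\ra R^{-3}\min\big(\|\Phi\|_1,\lambda^{-\frac34}\|\Phi\|\big).\]
Arguing as for~\eqref{eq:Q} and using Proposition~\ref{prop:avg}, the last two terms have norm $\lesssim_*\lambda R^{-3}$ and pairing $\lesssim_*\lambda^2R^{-3}$.

This proves~\eqref{eq:hier-phi}, with $\|\Ec_m\|\lesssim_*\lambda R^{-3}$. As $\lambda^2\|\Sbf\phi_m\|+\lambda\|\Qc^*\phi_{m+1}\|\lesssim_*\lambda^{5/4}$ and $\|\Qc\phi_{m-1}\|\lesssim_*1$, the bounds~\eqref{eq:Tphi} follow.
\end{proof}

\subsection{Structure of velocity averages}
We now split $a_k\phi_{m+1}$ into an incoming part and a part that has just been created from $\phi_m$. The commutation relations give
\begin{equation}\label{eq:comm}
a_{k,r}\Qc=\Qc a_{k,r}+\la\Theta_{k,r},1\ra\Gc_k+\sum_{q\ne0}a_q^*\,a\big(G_q^*(\ee_k\Theta_{k,r})\big)=\Qc a_{k,r}+\sum_lU_{k,r}^{(l)}\nabla_l.
\end{equation}
Here $U_{k,r}=U'_{k,r}+U''_{k,r}$ acts on vector fields $f\in\hh^d$ by
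\begin{equation}\label{eq:U}
U_{k,r}'f:=i\gamma_k\la\Theta_{k,r},1\ra B(\ee_{-k}\,k\cdot f),\qquad U''_{k,r}f:=\mathsf K\cdot\big(\ee_{-k}\la B_k\Theta_{k,r},f\ra_v\big),
\end{equation}
where $\la\cdot,\cdot\ra_v$ is the scalar product in velocity only, and $\mathsf K$ is the spatial Fourier multiplier with symbol $i\gamma_qq$. Note that $\|U_{k,r}\|\lesssim L^{-d/2}$ and that $U''_{k,r}f$ does not depend on $v$. Let $\vartheta(r)$ be the proportion of the interval $[2R^2,3R^2]$ that lies above $r$. For fixed $m\ge1$ and $1\le l\le m$, define
\[Y_k:=\frac1{\lambda R^2}\int_{2R^2}^{3R^2}e^{-t\Tb}a_{k,t}\phi_{m+1}\,dt,\qquad Z_{k,l}:=\int_0^\infty\vartheta(r)\,e^{-r\Tb}U^{(l)}_{k,r}\nabla_l\phi_m\,dr.\]
It is important that the multiplicative constants in the next lemma do not depend on $m$, $L$, or $\kappa$.

\begin{lem}\label{lem:dec}
We have
\begin{equation}\label{eq:dec}
\tn{\lambda^{-1}a_k\phi_{m+1}-Y_k+\textstyle\sum_lZ_{k,l}}=o(1),\qquad\tn{Y_k}^2\lesssim\Fc_{m+1}+o(1).
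\end{equation}
There are numbers $\delta_L(t_0)\lesssim1$, with $\lim_{t_0\uparrow\infty}\limsup_{L\uparrow\infty}\delta_L(t_0)=0$, such that for all $t_0\ge0$, all $f\in(\hh^{\otimes m})^d$, and all weights $|y|\le1$,
\begin{equation}\label{eq:tail}
\tn{\textstyle\int_{t_0}^\infty y(r)e^{-r\Tb}U_{k,r}^{(l)}f\,dr}\lesssim\delta_L(t_0)\|f\|.
\end{equation}
In addition, for all $1\le j,l\le m$,
\begin{align}
\tn{\chi_jZ_{k,l}}&\lesssim\|\chi_j\nabla_l\phi_m\|+o(1),\label{eq:Z1}\\
\sum_k\nu_k\|\chi_j\ee_k(x_j)Z_{k,l}\|&\lesssim\mathds1_{j=l}\|\chi_j\nabla_j\phi_m\|+o(1).\label{eq:Z2}
\end{align}
\end{lem}

\begin{proof}
We proceed in three steps.

\step1{Proof of~\eqref{eq:dec}.}
Apply $a_k$ to the identity $\phi_{m+1}=e^{-t\Tb}\phi_{m+1}+\int_0^te^{-r\Tb}\Tb\phi_{m+1}dr$, and average over $t\in[2R^2,3R^2]$. Using $a_ke^{-r\Tb}=e^{-r\Tb}a_{k,r}$ and~\eqref{eq:Tphi}, we get
\[\tn{\lambda^{-1}a_k\phi_{m+1}-Y_k+\textstyle\int_0^\infty\vartheta(r)e^{-r\Tb}a_{k,r}\Qc\phi_m\,dr}\lesssim_*R^{-1}.\]
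We now insert~\eqref{eq:comm}. For $r\le3R^2$,
\[\tn{a_{k,r}\phi_m}=\tn{a_ke^{-r\Tb}\phi_m}\lesssim_*\lambda\varrho_m+r\|\Tb\phi_m\|\lesssim_*\lambda R^2.\]
As $a_{k,r}\phi_m$ lies in the subspace $\{\Sbf\le2\lambda^{-3/2}\}$, the contribution of $\Qc a_{k,r}\phi_m$ is $\lesssim_*\lambda^{1/4}R^4$, which tends to $0$. This proves the first claim. The bound on $Y_k$ follows from Jensen's inequality and~\eqref{eq:flux2}.

\step2{Proof of~\eqref{eq:tail}.}
For $U'$, we use the exponential decay in~\eqref{eq:LD1}. For $U''$, note that on the mode $q$ of particle $l$ the integral takes the form $i\gamma_qq\cdot\int\Theta_{-q,r}(v_l)F_q(r)\,dr$, where $F_q(r)$ depends on the other particles only and
\[\sum_q\|F_q(r)\|^2\le L^{-d}\|\la B_k\Theta_{k,r},f\ra_{v_l}\|^2.\]
As $|q|\gamma_q^2\lesssim1$, the second bound in~\eqref{eq:LD2} gives
\begin{equation}\label{eq:Zk}
\Big\|\int_{t_0}^\infty y(r)e^{-r\Tb}U_{k,r}^{(l)}f\,dr\Big\|^2\lesssim L^{-d}\gamma_k^2e^{-c|k|t_0}\|f\|^2+L^{-d}\int_{t_0}^\infty\|\la B_k\Theta_{k,r},f\ra_{v_l}\|^2dr.
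\end{equation}
Using~\eqref{eq:LD1} and $\|(B_k-1)\Theta_{k,r}\|\lesssim e^{-c|k|r}$, we deduce~\eqref{eq:tail} with
\[\delta_L(t_0)^2:=\sup_{\xi\in\R^d}L^{-d}\sum_k\hat W(k)\Big(e^{-c|k|t_0}+|k|\int_{t_0}^\infty\la\xi-rk\ra^{-2}dr\Big)\lesssim1.\]
Let $0<\epsilon<1$. The modes $|k|\le\epsilon$ contribute $O(\epsilon)$ to this sum. For $|k|>\epsilon$, the last term in brackets is $O(\epsilon)$ unless $\xi$ is within distance $\epsilon^{-1}$ of $\{rk:r\ge t_0\}$. In that case, $k$ lies in a cone with axis $\xi$ and aperture $O(\epsilon^{-2}t_0^{-1})$. As $d\ge2$, this gives
\[\delta_L(t_0)^2\lesssim\epsilon+e^{-c\epsilon t_0}+\epsilon^{-2}t_0^{-1}+L^{-1},\]
and the claim follows.

\step3{Proof of~\eqref{eq:Z1} and~\eqref{eq:Z2}.}
Let $f:=\nabla_l\phi_m$, whose norm is asymptotically bounded. For $j\ne l$, the operator $\chi_j$ commutes with all factors in $Z_{k,l}$ except $e^{-rT^{(j)}}$, for which we have~\eqref{eq:mono1}. The proof of~\eqref{eq:Zk} with $t_0=0$ then applies to $\chi_jZ_{k,l}$, with $\chi_jf$ in the right-hand side and an error $O(\lambda^\infty)$. This proves~\eqref{eq:Z1} for $j\ne l$.

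In the three remaining cases, we may restrict the integral defining $Z_{k,l}$ to a fixed interval $[0,t_0]$. Indeed, by~\eqref{eq:tail} and $L^{-d}\sum_k\nu_k\lesssim1$, the rest contributes $\lesssim\delta_L(t_0)\|f\|$ to both left-hand sides, and we can let $t_0\uparrow\infty$ after $N$ and $L$. So let $r\le t_0$.

For~\eqref{eq:Z1} with $j=l$, we use~\eqref{eq:mono1}, then~\eqref{eq:chi0} to discard $U''$ and to replace $B$ by $1$, and finally~\eqref{eq:line}:
\[\tn{\chi_le^{-r\Tb}U^{(l)}_{k,r}f}\lesssim\tn{\chi_l\ee_{-k}(x_l)f}+o(1)=o(1).\]
For~\eqref{eq:Z2} with $j\ne l$, we use $\|U_{k,r}\|\lesssim L^{-d/2}$, the Cauchy-Schwarz inequality, and~\eqref{eq:line}:
\[\sum_k\nu_k\|\chi_j\ee_k(x_j)e^{-r\Tb}U^{(l)}_{k,r}f\|\lesssim\tn{\chi_j\ee_k(x_j)e^{-rT^{(j)}}f}=o(1).\]
For~\eqref{eq:Z2} with $j=l$, we use~\eqref{eq:mono2}, \eqref{eq:chi0}, and $\ee_k\ee_{-k}=L^{-d}$:
\[\|\chi_j\ee_k(x_j)e^{-r\Tb}U^{(j)}_{k,r}f\|\le CL^{-d}\nu_ke^{-c|k|r}\|\chi_jf\|+C_{L,t_0}\la k\ra R^{-1}\|f\|.\]
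It remains to integrate in $r$ and to note that $L^{-d}\sum_k\nu_k^2|k|^{-1}\lesssim1$.
\end{proof}

\subsection{Energy estimate for incoming particles}
We can now estimate the incoming flux.

\begin{proof}[Proof of Proposition~\ref{prop:in}]
We split the proof into four steps.

\step1{Balance law.}
Set
\[\Jc_m:=\lambda^{-1}\Rea\la\Qc\Omega\phi_m,\phi_{m+1}\ra=\Rea\sum_k\sum_{j,l=1}^m\big\la G_k^{(l)}\chi_j^2\phi_m,\lambda^{-1}a_k\phi_{m+1}\big\ra=\Jc_m'+\Jc_m'',\]
where $\Jc_m'$ collects the terms with $j\ne l$ and $\Jc''_m$ those with $j=l$. By~\eqref{eq:chi0}, \eqref{eq:apriori}, \eqref{eq:Q}, and Proposition~\ref{prop:avg},
\begin{equation}\label{eq:Jbound}
\limsup_{N\uparrow\infty}\,\sup_{u_\circ}\big(|\Jc_m'|+|\Jc_m''|\big)\lesssim_{p,\kappa}m^\frac92.
\end{equation}
Consider now the operators in the opposite order. As $\|[a_k,\Omega]\|=O(\lambda^\infty)$, we have
\[\lambda^{-1}\Rea\la\Omega\Qc\phi_m,\phi_{m+1}\ra=\Rea\sum_k\sum_{j,l=1}^m\big\la\chi_j^2G_k^{(l)}\phi_m,\lambda^{-1}a_k\phi_{m+1}\big\ra+o(1)=\Jc'_m+o(1).\]
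Indeed, the two operators commute for $j\ne l$. By~\eqref{eq:chi0} and~\eqref{eq:line}, each term with $j=l$ is bounded by $CL^{(1-d)/2}\|\phi_m\|_1\varrho_{m+1}+o(1)$, and this is $o(1)$ because Proposition~\ref{prop:avg} is uniform in $L$.

Testing~\eqref{eq:hier-phi} with $\lambda^{-2}\Omega\phi_m$, and using~\eqref{eq:flux1} and~\eqref{eq:chi0}, we thus obtain, with $\Jc'_0=0$,
\begin{equation}\label{eq:balance}
\tfrac12\Fc_m+\kappa\Dc_m=\Jc_m''+\Jc'_m-\Jc'_{m-1}+o(1).
\end{equation}
In particular, $\Fc_m$ and $\Dc_m$ are asymptotically bounded.

\step2{Proof that $|\Jc_m'|\lesssim m\big((\Dc_m\Fc_{m+1})^{1/2}+\Dc_m\big)+o(1)$.}
Moving one factor $\chi_j$ to the other side of the scalar product,
\[|\Jc_m'|^2\le\Big(\sum_j\sum_k\nu_k^{-1}\Big\|\sum_{l:l\ne j}G_k^{(l)}\chi_j\phi_m\Big\|^2\Big)\Big(\sum_j\tn{\chi_j\lambda^{-1}a_k\phi_{m+1}}^2\Big).\]
The first factor is $\lesssim m\Dc_m$, as in~\eqref{eq:Q}. By~\eqref{eq:dec} and~\eqref{eq:Z1}, the second one is
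\[\lesssim m\tn{Y_k}^2+m\sum_{j,l}\tn{\chi_jZ_{k,l}}^2+o(1)\lesssim m(\Fc_{m+1}+\Dc_m)+o(1).\]

\step3{Proof that $|\Jc_m''|\lesssim(\Dc_m\Fc_{m+1})^{1/2}+\Dc_m+o(1)$.}
Here no factor $m$ may be lost. Let $f_j:=\chi_j\nabla_j\phi_m$, so that $\sum_j\|f_j\|^2\le\Dc_m$, and let
\[\Xi_{k,j}:=i\gamma_k\,\ee_{-k}(x_j)\,\chi_j\,k\cdot f_j.\]
By~\eqref{eq:chi0}, we can replace $G_k^{(j)}\chi_j^2\phi_m$ by $\Xi_{k,j}$ in $\Jc''_m$, up to an error $o(1)$. Then~\eqref{eq:dec} gives
\[\Jc_m''=\Rea\sum_k\sum_j\Big\la\Xi_{k,j},Y_k-\sum_lZ_{k,l}\Big\ra+o(1).\]
By~\eqref{eq:Z2}, the terms involving $Z$ are bounded by
\[\sum_{j,l}\|f_j\|\sum_k\nu_k\|\chi_j\ee_k(x_j)Z_{k,l}\|\lesssim\Dc_m+o(1).\]
For the terms involving $Y$, we use that the $\Xi_{k,j}$'s are almost orthogonal. For $j\ne l$, by~\eqref{eq:line},
\[\sum_k\nu_k^{-1}|\la\Xi_{k,j},\Xi_{k,l}\ra|\le\|f_j\|\,L^{-\frac d2}\sum_k\nu_k\|\chi_j\ee_k(x_j)\chi_lf_l\|\lesssim L^{\frac{1-d}2}\|f_j\|\|f_l\|=o(1).\]
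Hence $\sum_k\nu_k^{-1}\|\sum_j\Xi_{k,j}\|^2\lesssim\Dc_m+o(1)$, and the claim follows from the bound on $Y_k$ in~\eqref{eq:dec}.

\step4{Conclusion.}
Multiply~\eqref{eq:balance} by $m^{-5}$ and sum over $1\le m\le n$. After a summation by parts, the coefficient of $\Jc_m'$ for $m<n$ is $m^{-5}-(m+1)^{-5}\le5m^{-6}$, which compensates for the factor $m$ in Step~2. We obtain
\[\sum_{m=1}^nm^{-5}\big(\tfrac12\Fc_m+\kappa\Dc_m\big)\le n^{-5}\Jc_n+C\sum_{m=1}^{n-1}m^{-5}\big((\Dc_m\Fc_{m+1})^\frac12+\Dc_m\big)+o(1),\]
where $C$ only depends on $d,W$. By Young's inequality, there is $\kappa_0=\kappa_0(d,W)$ such that the second right-hand side term is at most $\sum_{m\le n}m^{-5}(\frac14\Fc_m+\kappa_0\Dc_m)$. For $\kappa\ge\kappa_0$ and $m\le n$, the bound~\eqref{eq:Jbound} then yields
\[\limsup_{L\uparrow\infty}\,\limsup_{N\uparrow\infty}\,\sup_{u_\circ}\Fc_m\lesssim_{p,\kappa}m^5n^{-\frac12}.\]
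It remains to let $n\uparrow\infty$.
\end{proof}

\section{Lenard-Balescu limit}\label{sec:LB}
We prove Theorem~\ref{th:main} in four steps. Fix $m\ge1$ and $p>0$. Let $\Lc_\kappa^{[m]}:=\dG(\Lc_\kappa)$ on $\Hc_m^0$. Similarly, for a one-particle form $\Bc$, we write $\Bc^{[m]}$ for the sum of its actions on the $m$ variables. Let $\bar\psi_m$ be the average of $\psi_m$ over all positions. It belongs to $\Hc_m^0$, because $I_m$ vanishes on tensors with a constant factor.

\step1{Closure of the hierarchy for $\kappa\ge\kappa_0$.}
We show that, for every polynomial $\Phi\in\Hc_m^0$,
\begin{equation}\label{eq:closed}
\la(p+\kappa\Sbf)\Phi,\bar\psi_m\ra+\Bc_{(L)}^{[m]}(\Phi,\bar\psi_m)=\la\Phi,\psi_m^\circ\ra+o(1),
\end{equation}
where
\[\Bc_{(L)}(\varphi,g):=\sum_k\int_0^\infty\big\la G_k(\ee_0\varphi),e^{-rT}U_{k,r}(\ee_0\nabla g)\big\ra\,dr.\]
First fix $L$ and let $N\uparrow\infty$, with arbitrary data $u_\circ$ depending on $N$. By~\eqref{eq:hier}, any weak limit point of $\psi_m$ in $H^1$ lies in the kernel of $\Tb$. By Lemma~\ref{lem:LD}(iii), the spectrum of $\Tb$ is absolutely continuous on every mode $(k_1,\ldots,k_m)\ne0$, so the limit does not depend on positions. As $\Xb\to1$ strongly in $H^1$, we deduce
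\begin{equation}\label{eq:weak}
\psi_m-\bar\psi_m\rightharpoonup0,\qquad\phi_m-\bar\psi_m\rightharpoonup0,\qquad\text{in $H^1$, as $N\uparrow\infty$}.
\end{equation}

We test~\eqref{eq:hier} with $\lambda^{-2}\Phi$. Since $\Tb\Phi=0$ and $\Qc^*\Phi=0$, this gives
\[\la(p+\kappa\Sbf)\Phi,\bar\psi_m\ra-\la\Phi,\psi_m^\circ\ra=\sum_k\la\Gc_k\Phi,\lambda^{-1}a_k\psi_{m+1}\ra+\la\Rc\Phi,\psi\ra.\]
The last term is $o(1)$ by Lemma~\ref{lem:BBGKY}(ii) and~\eqref{eq:weak}. For large $N$, replacing $\psi_{m+1}$ by $\phi_{m+1}$ only multiplies the $k$-th term of the sum by $e^{-2|k|/R^3}$, so the error is $o(1)$ by Proposition~\ref{prop:avg}. By~\eqref{eq:dec} and Proposition~\ref{prop:in}, the right-hand side is therefore equal to
\[-\sum_k\sum_{j,l=1}^m\la G_k^{(j)}\Phi,Z_{k,l}\ra+o(1).\]
Restricted to times $r\le t_0$, this expression is a bounded linear form of $\phi_m\in H^1$ that does not depend on $N$ once $2R^2\ge t_0$. By~\eqref{eq:weak}, we may replace $\phi_m$ by $\bar\psi_m$ in it. By~\eqref{eq:tail}, the times $r>t_0$ are negligible for both functions as $t_0\uparrow\infty$. We are left with
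\[-\sum_k\sum_{j,l=1}^m\int_0^\infty\la G_k^{(j)}\Phi,e^{-r\Tb}U^{(l)}_{k,r}\nabla_l\bar\psi_m\ra\,dr+o(1).\]
For $j\ne l$, particle $j$ is in the mode $-k$ on the left and in the mode $0$ on the right, so these terms vanish. The terms with $j=l$ give $-\Bc_{(L)}^{[m]}(\Phi,\bar\psi_m)$, and~\eqref{eq:closed} follows.

\step2{Identification of the collision operator.}
Set $f_k:=B_k(k\cdot\nabla\varphi)$ and $f_k':=B_k(k\cdot\nabla g)$. From~\eqref{eq:U} and $T_{-k}=-T_k$, we compute
\[\Bc_{(L)}(\varphi,g)=L^{-d}\sum_k\gamma_k^2\int_0^\infty\Big(\la\Theta_{k,r},1\ra\la f_k,e^{rT_k}f_k'\ra-\la\Theta_{k,r},f_k'\ra\la f_k,\Theta_{k,r}\ra\Big)dr.\]
In the integrand, changing $k$ into $-k$ amounts to changing $r$ into $-r$. We may thus replace $\int_0^\infty$ by $\frac12\int_\R$. By~\eqref{eq:LD3} and $(1-\Pi_k)B_k=1-\Pi_k$, we conclude
\[\Bc_{(L)}=L^{-d}\sum_k\Bc_k,\]
with $\Bc_k$ as in~\eqref{eq:Bk}. If $\varphi$ is a polynomial, the map $k\mapsto\Bc_k(\varphi,\cdot)$ is continuous and rapidly decaying with values in the dual of $H^1$. These Riemann sums therefore converge in norm as $L\uparrow\infty$.

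As $\|\bar\psi_m\|_1$ and $\|\psi_m^\circ\|$ are asymptotically bounded, we may replace $\Bc_{(L)}$ by $\Bc$ in~\eqref{eq:closed}, and then extend this relation by density to all $\Phi\in\Hc^0_m\cap H^1$. Applying it to $(p+\Lc^{[m]}_\kappa)^{-1}\Phi$, we obtain for all $\Phi\in\Hc_m^0$ and $\kappa\ge\kappa_0$,
\begin{equation}\label{eq:Delta}
\Delta(\kappa):=\big\la I_m\Phi,(p+H_N)^{-1}u_\circ\big\ra-\big\la\Phi,(p+\Lc_\kappa^{[m]})^{-1}\bar\psi_m^\circ\big\ra=o(1).
\end{equation}

\step3{Proof that~\eqref{eq:Delta} holds for all $\kappa>0$.}
For fixed $N,L,u_\circ$, the function $\Delta$ extends holomorphically to $\{\Rea\kappa>0\}$, with $|\Delta|\le2p^{-1}\|\Phi\|$. For the second term in~\eqref{eq:Delta}, this follows from the Lax-Milgram theorem, since $\bar\psi_m^\circ$ does not depend on $\kappa$ and has norm at most~$1$. For the first term, recall that for real $\kappa>0$ the kinetic Fokker-Planck operator $H_N$ is essentially maximal accretive on smooth compactly supported functions; see e.g.~\cite[Chapter~5]{HN}. By Trotter's product formula, this term is the limit as $n\uparrow\infty$ of
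\[\int_0^\infty e^{-pt}\Big\la I_m\Phi,\big(e^{-\frac tn\lambda^{-2}\Ac_N}e^{-\frac tn\kappa\Sc_N}\big)^nu_\circ\Big\ra\,dt.\]
These functions of $\kappa$ are holomorphic and bounded by $p^{-1}\|\Phi\|$ on the half-plane, so Montel's theorem provides the extension.

Assume that~\eqref{eq:Delta} fails at some $\kappa_1>0$. Then there are $\epsilon>0$ and $L_n\uparrow\infty$ such that, for each $n$, we have $|\Delta(\kappa_1)|\ge\epsilon$ for arbitrarily large $N$ and suitable $u_\circ$. By Step~2 and a diagonal argument, we can choose such $N_n$ and data so that the corresponding functions $\Delta_n$ tend to $0$ at every rational $\kappa\ge\kappa_0$. Vitali's theorem then gives $\Delta_n\to0$ on the whole half-plane, a contradiction.

\step4{Conclusion.}
Let $\kappa>0$. Taking the supremum over $u_\circ$ in~\eqref{eq:Delta} gives
\[\|(p+H_N^*)^{-1}I_m\Phi-I_m(p+\Lc_\kappa^{[m]})^{-1}\Phi\|=o(1).\]
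The reflection $x_j\mapsto-x_j$ of all positions preserves $M_N$, exchanges $H_N$ and $H_N^*$, and leaves functions of velocities unchanged. Writing $\mathsf R_N:=(p+H_N)^{-1}$ and $\mathsf R:=(p+\Lc_\kappa^{[m]})^{-1}$, we thus also have
\[\|(\mathsf R_NI_m-I_m\mathsf R)\Phi\|=o(1).\]
As these operators are uniformly bounded, this holds uniformly for $\Phi$ in compact subsets of $\Hc_m^0$. We pass to semigroups by the usual Trotter-Kato argument. Setting $D(t):=I_me^{-t\Lc_\kappa^{[m]}}-e^{-tH_N}I_m$, we have
\[\mathsf R_ND(t)\mathsf R\Phi=\int_0^te^{-(t-s)H_N}(I_m\mathsf R-\mathsf R_NI_m)e^{-s\Lc_\kappa^{[m]}}\Phi\,ds.\]
This is $o(1)$ uniformly for $t\le t_*$, and so is its difference with $D(t)\mathsf R^2\Phi$. The range of $\mathsf R^2$ being dense, we obtain for all $\Phi\in\Hc_m^0$,
\begin{equation}\label{eq:semi}
\sup_{0\le t\le t_*}\big\|e^{-tH_N}I_m\Phi-I_me^{-t\Lc_\kappa^{[m]}}\Phi\big\|=o(1).
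\end{equation}
We apply this to $\Phi=g_\circ^{\otimes m}/\sqrt{m!}$ and sum over $m$. The series converges uniformly in $N,L,t$, as $I_m$ is a contraction on $\Hc^0_m$. By Lemma~\ref{lem:Gram} and~\eqref{eq:Liouville}, the result is~\eqref{eq:main}.

Finally, the adjoint of the restriction of $I_1$ to $\Hc_1^0$ is a contraction that sends $F_N/M_N$ to $N^{1/2}(f_N/M-1)$ and $\Pc_N[g]$ to $g$. This gives the statement on $f_N$.\qed

\section{Vanishing noise, fluctuations, and tagged particle}

\begin{proof}[Proof of Corollary~\ref{cor:van}]
Let $\{g_j\}_{j\ge1}$ be dense in $L^2_0(M)$. By Theorem~\ref{th:main} with $\kappa=1/n$ and $t_*=n$, we can find $L^{(n)}\ge n$ and an increasing sequence $N^{(n)}\ge n(L^{(n)})^d$ with the following property: the supremum in~\eqref{eq:main} is at most $1/n$ for $L=L^{(n)}$, $N\ge N^{(n)}$, and $g_\circ\in\{g_1,\ldots,g_n\}$. For $N^{(n)}\le N<N^{(n+1)}$, set $L_N:=L^{(n)}$ and $\kappa_N:=1/n$. By Lemma~\ref{lem:Gram}, the map $g\mapsto\Pc_N[g]$ is Lipschitz on bounded sets, uniformly in $N$ and $L$. The conclusion follows by density and by Remark~\ref{rem:form}.
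\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:CLT}]
Under $M_N$, velocities are independent. For real $\varphi\in L^2_0(M)$, a second-order Taylor expansion gives, as $N\uparrow\infty$,
\[\|\Pc_N[i\varphi]\|^2\to e^{\|\varphi\|^2},\qquad\la e^{i\zeta_0^N(\varphi)},\Pc_N[i\varphi]\ra\to e^{\frac12\|\varphi\|^2}.\]
Hence $e^{i\zeta_0^N(\varphi)}-e^{-\frac12\|\varphi\|^2}\Pc_N[i\varphi]\to0$ in $L^2(M_N)$. In the slow time variable, the Markov semigroup of~\eqref{eq:traj} is $e^{-tH_N^*}$, and Theorem~\ref{th:main} applies to it by reflection of positions. Setting $\varphi_t:=e^{-t\Lc_\kappa}\varphi$, we deduce
\[\Big\|e^{-tH_N^*}e^{i\zeta_0^N(\varphi)}-e^{i\zeta_0^N(\varphi_t)-\frac12(\|\varphi\|^2-\|\varphi_t\|^2)}\Big\|_{L^2(M_N)}=o(1).\]
The Gaussian Markov process $\zeta$ satisfies the same relation without error. For times $t_1<\ldots<t_n$, the Markov property and stationarity allow us to apply it $n-1$ times in $\E[\exp(i\sum_j\zeta^N_{t_j}(\varphi_j))]$, starting from the last time. What remains is a characteristic function at a single time, which converges by the classical CLT.
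\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tag}]
Give each particle a label $\sigma_j\in\{\pm1\}$ that is constant in time and does not affect the dynamics, and multiply $M_N$ by the uniform measure on labels. Replace $L^2(M)$ by the corresponding space of functions of $(v,\sigma)$. Let $P$ be the average over $(v,\sigma)$, and let $\Pi_k$ still be the projection onto functions of $w_k$ alone. On the new functions $\sigma f(v)$, we have $P=\Pi_k=0$, $A=B=1$, and $T=v\cdot\nabla_x$. The relations $\nabla_vP=0$, $P\nabla_v^*=0$, $PvP=0$ still hold, as do~\eqref{eq:chi0} and Lemmas~\ref{lem:LD} and~\ref{lem:chi}. The proof of~\eqref{eq:semi} therefore applies without change, with $\Bc$ defined by~\eqref{eq:Bk}.

Since $\Pi_k$ vanishes on functions that are odd in $\sigma$, formula~\eqref{eq:Bk} gives $\Lc_\kappa(\sigma g)=\sigma\,\nabla_v^*\cdot(\kappa+\mathsf D)\nabla_vg$. Applying~\eqref{eq:semi} with $m=1$ and $\Phi=\sigma g_\circ$, we get
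\[\sup_{0\le t\le t_*}\Big\|N^{-\frac12}\sum_{j=1}^N\sigma_j\Big(e^{-tH_N}[g_\circ(v_j)]-g(t,v_j)\Big)\Big\|=o(1).\]
By orthogonality of the labels and by exchangeability, this norm equals $\|e^{-tH_N}[g_\circ(v_1)]-g(t,v_1)\|_{L^2(M_N)}$.
\end{proof}

\end{document}
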